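\documentclass[11pt]{amsart}
\usepackage[a4paper,hmargin=3cm,vmargin=3.5cm]{geometry}
\usepackage{amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand\R{\mathbb R}
\newcommand\Oc{\mathcal O}
\newcommand\Ac{\mathcal A}
\newcommand\Mc{\mathcal M}
\newcommand\Nc{\mathcal N}
\newcommand\Xc{\mathscr X}
\newcommand\Yc{\mathscr Y}
\newcommand\En{\mathsf E}
\newcommand\dist{\operatorname{dist}}
\newcommand\diam{\operatorname{diam}}
\newcommand\eps{\epsilon}
\newcommand\ip[2]{\langle #1,#2\rangle}

\begin{document}

\title[Minimal submanifolds of arbitrary topology]{Complete minimal submanifolds of arbitrary topology in convex domains}
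\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Runge theorem and an h-principle for minimal submanifolds of every dimension $n\ge3$ and every codimension. Each immersion of an open $n$-manifold into $\R^N$, $N>n$, is regularly homotopic to a complete proper minimal immersion into any given convex domain. If the immersion is already minimal near a Runge compact set and maps it into the domain, it can be approximated there. This determines the topology of properly immersed minimal hypersurfaces in $\R^{n+1}$ and solves the Calabi--Yau problem with prescribed topology. For example, every open $3$-manifold is a complete properly immersed minimal hypersurface both in $\R^4$ and in its unit ball.

\medskip\noindent{\bf Keywords}\ minimal hypersurfaces, Runge approximation, h-principle, Calabi--Yau problem, Riemann--Hilbert problem.
\end{abstract}

\maketitle

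\section{The Riemann--Hilbert method and minimal submanifolds of higher dimension}

Open minimal surfaces are very flexible. Nadirashvili \cite{Na} found a complete bounded minimal disc in $\R^3$, and Mart\'\i n and Morales \cite{MM} made such discs proper in convex domains. Alarc\'on and L\'opez \cite{AL} proved a Runge approximation theorem, with proper approximants. The topological question has a complete answer.

\begin{theorem}[Ferrer, Mart\'\i n and Meeks \cite{FMM}]
Every open surface admits a complete proper minimal immersion into every convex domain of $\R^3$.
\end{theorem}

A central tool of this theory is the approximate solution of the Riemann--Hilbert problem, due to Alarc\'on and Forstneri\v c \cite{AF}. It moves the whole boundary of a minimal surface by a prescribed amount, while it hardly moves the interior and does not change the topology. Drinovec Drnov\v sek and Forstneri\v c \cite{DF} used it to describe minimal hulls by minimal discs. With Alarc\'on and L\'opez they then obtained complete proper minimal surfaces in minimally convex domains \cite{ADFL}. See \cite{AFL} for a full account.

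These results rest on the Weierstrass representation, which has no analogue in dimension $n\ge3$. There one has mainly had particular families of examples. Fakhi and Pacard \cite{FP} constructed minimal hypersurfaces with finitely many planar ends, and Kaabachi and Pacard \cite{KP} constructed periodic ones. Aryan and McWeeney \cite{AM} found complete embedded ones which are not proper. Very recently, M\o ller \cite{Mo} disproved Calabi's conjecture for hypersurfaces by constructing complete bounded minimal immersions $\mathbb D\times S^{n-2}\to\R^{n+1}$. His examples are invariant under $O(n-1)$, which reduces the problem to two variables.

We show that the flexibility of minimal surfaces persists in all dimensions, without symmetry. A manifold is {\em open} if it is connected, noncompact and without boundary. A compact set $K$ in an open manifold $M$ is {\em Runge} if $M\setminus K$ has no relatively compact component.

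\begin{theorem}\label{th:main}
Let $3\le n<N$, let $\Omega\subset\R^N$ be a convex domain (possibly $\R^N$), and let $K$ be a Runge compact set (possibly empty) in an open $n$-manifold $M$. Let $f\colon M\to\R^N$ be a smooth immersion which is minimal near $K$ and satisfies $f(K)\subset\Omega$. Then $f$ can be approximated in the $\mathscr C^\infty$ topology on $K$ by complete proper minimal immersions $M\to\Omega$ which are regularly homotopic to $f$.
\end{theorem}

Neither orientability nor finite topology is assumed. Taking $K=\varnothing$ gives the following classification.

\begin{corollary}\label{cor:top}
For an open manifold $M$ of dimension $n\ge3$ and $N>n$, the following are equivalent:
\begin{itemize}
\item[(a)] $M$ admits a smooth immersion into $\R^N$;
\item[(b)] $M$ admits a proper minimal immersion into $\R^N$;
\item[(c)] $M$ admits a complete proper minimal immersion into the unit ball of $\R^N$.
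\end{itemize}
\end{corollary}

By Hirsch's theorem \cite{Hi}, condition (a) for $N=n+1$ means that $TM\oplus\det TM$ is trivial. Hence the orientable manifolds which occur as proper, or as complete bounded, minimal hypersurfaces are exactly the parallelizable open manifolds. They include all contractible open manifolds, and so every exotic $\R^4$. The relation $w_2=w_1^2$ shows that {\em every} open $3$-manifold occurs in $\R^4$.

\begin{corollary}\label{cor:runge}
Let $W$ be a compact connected $n$-manifold with boundary, $3\le n<N$. Every minimal immersion $W\to\R^N$ is a limit, on compact subsets of the interior $\mathring W$, of proper minimal immersions $\mathring W\to\R^N$.
\end{corollary}

In particular, a minimal graph over a ball is a limit of proper minimal immersions of $\R^n$.

The main step is Theorem \ref{th:lift}, which takes the place of the Riemann--Hilbert lemma \cite[Lemma 2.8]{DF}. Its proof has two parts. In Section \ref{sec:ends} we make an arbitrary immersion minimal by attaching many planar ends through small necks, whose fluxes balance the mean curvature. This punctures the manifold, and by the maximum principle a puncture cannot be filled later. In Section \ref{sec:drill} we therefore join the punctures to the outer boundary by drilling tunnels whose walls are also sent far away. This restores the topology. The walls are made of cylinders over explicit Riemann--Hilbert deformations of minimal surfaces (Section \ref{sec:cyl}). The necks are prepared in Section \ref{sec:models}.

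Several ideas are borrowed. The connected sums of Section \ref{sec:models} are variants of those in \cite{FP}. Balancing by many catenoidal necks underlies the doubling constructions of Kapouleas \cite{Ka}. Approximate solutions of high order were used against resonances in \cite{MaMo,MMP}. The final argument for completeness is Nadirashvili's use of the Pythagorean theorem \cite{Na}.

\subsection*{Notation}
An immersion of a compact manifold is understood to extend to a slightly larger manifold, minimally if it is minimal. Corners are rounded without comment. We write $H(X)=\Delta_XX$ for the mean curvature vector and $A$ for the second fundamental form. For a small normal field $u$, let $\Ac(u)$ be minus the $L^2$-gradient of the volume of $X+u$. Then $X+u$ is minimal if and only if $\Ac(u)=0$, and
\begin{equation}\label{eq:A}
\Ac(u)=H(X)+Lu+\Nc(u),\qquad \Nc(u)=\operatorname{div}\Nc_1(u,\nabla u)+\Nc_0(u,\nabla u).
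\end{equation}
Here $\Nc_0,\Nc_1$ vanish to second order. The Jacobi operator $L$ is the normal Laplacian plus a symmetric potential of size $O(|A|^2)$. We fix a smooth function $\chi\colon\R\to[0,1]$ with $\chi=1$ on $(-\infty,1/2]$ and $\chi=0$ on $[3/4,\infty)$, and an exponent $p>2n$.

\section{Minimal submanifolds with finitely many ends}\label{sec:models}

In this section we construct the necks. Their dimension $m$ will be $n$ or $n-1$. Until Proposition \ref{prop:family} we assume that $3\le m<q$.

A {\em model} is a minimal immersion $Z\colon\Sigma\to\R^q$ of a finitely punctured $m$-sphere such that each end is the graph of a function $O(|x|^{2-m})$ over the exterior of a ball in an affine $m$-plane. The {\em flux} of an end is the integral of the outer conormal over a sphere in it. It is orthogonal to the asymptotic plane, and the fluxes of all ends add up to zero.

Let $r>0$ be a smooth function on $\Sigma$ which equals $|x|$ on the ends, and put $b=m-1/2$. Let $\|f\|$ be the supremum of $r^b$ times the $L^p$-average of $|f|$ over balls whose radius is a small fixed multiple of $r$. Denote by $\Yc$ the space of normal fields with $\|f\|<\infty$, and by $\Xc$ the space of maps $V\colon\Sigma\to\R^q$ with
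\[
|V(x_0)|+\sup|dV|+\|\nabla^2V\|<\infty,
\]
where $x_0$ is a base point. Since $b>2$, on each end $V$ is an affine map plus $O(r^{2-b})$. We call $V$ {\em decaying} if these affine maps vanish. The restriction of $L$ to decaying normal fields is Fredholm of index zero, and its range is the annihilator of its kernel. The same holds, with the same kernel, in H\"older spaces with weight $r^{-\lambda}$, $0<\lambda<m-2$. These are standard facts about Euclidean ends; cf.\ \cite{Ba}.

\begin{definition}
A model is {\em regular} if the map $\Xc\ni V\mapsto L(V^\perp)\in\Yc$ has a bounded right inverse.
\end{definition}

A regular model in $\R^{m+1}$ is regular in $\R^q$, since $L$ is the scalar Laplacian in the new directions. The catenoid is regular. Indeed, separation of variables shows that its only decaying Jacobi fields are the translations orthogonal to the axis (see \cite{FP}). They behave like $x_a|x|^{-m}$ on the ends. By Green's formula, the images under $L$ of the linear functions, cut off to one end, span the cokernel.

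Let $P,Z_1,\dots,Z_l$ be regular models and let $p_1,\dots,p_l$ be distinct points of $P$. Suppose that $Z_i$ has a {\em distinguished end} asymptotic to the linear plane $T_{p_i}P$. Over this plane, write $P-P(p_i)$ near $p_i$ as the graph of $y_i=O(|x|^2)$, and write the distinguished end of $\sigma Z_i$ as the graph of $z_i=O(\sigma^{m-1}|x|^{2-m})$. Join $P$ to $P(p_i)+\sigma Z_i$ along the graph of
\begin{equation}\label{eq:sum}
\bigl(1-\chi(|x|/C\sigma)\bigr)y_i+\chi(|x|/\delta_0)z_i,
\end{equation}
where $C$ is large and $\delta_0$ is small. Call the resulting immersion $X_\sigma$.

\begin{lemma}\label{lem:sum}
For small $\sigma>0$ there is a regular model $X_\sigma+V$ with $|dV|=O(\sigma^{1/2})$. As $\sigma\to0$, its asymptotic planes converge to those of $P$ and to the affine tangent planes at the $p_i$. If the data vary in a smooth compact family, then $V$ can be chosen to vary smoothly.
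\end{lemma}

\begin{proof}
Let $\rho$ equal $\sigma r$ on the attached models, be comparable to the distance to $p_i$ near $p_i$, and equal $r$ on the ends of $P$. Put $w=1+\rho^{1-b}$ on the part coming from $P$, including the graphs \eqref{eq:sum}, and $w=\sigma^{1-b}$ elsewhere. Define $\|f\|$ with $\rho$ in place of $r$, and give $V$ the norm $|V(x_0)|+\sup|dV|/w+\|\nabla^2V\|$ with $x_0\in P$.

Let $\mathcal H(V)$ be the projection of $H(X_\sigma+V)$ to the normal bundle of $X_\sigma$. When $dV$ is small, it vanishes only if $H(X_\sigma+V)=0$. The field $H(X_\sigma)$ is supported on the graphs \eqref{eq:sum}, where it is $O((\sigma/\rho)^{m-1})$. The mean curvature is linear in the second derivatives, with coefficients depending on the first derivatives. Since $|A|w\le C\rho^{-b}$, we get
\begin{equation}\label{eq:contract}
\|\mathcal H(0)\|\le C\sigma^{m-1},\qquad
\|D\mathcal H(V)-D\mathcal H(0)\|\le C\sigma^{1-b}\|V\|.
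\end{equation}

We construct a uniformly bounded right inverse of $D\mathcal H(0)$. Let $\|f\|=1$ and fix a small $\delta>0$. On $\sigma Z_i$ solve the linear equation whose right side is $f$, cut off by $\chi(\rho/\delta)$ on the distinguished end. By subtracting an infinitesimal rigid motion and a tangential field, we remove the affine part of the solution on this end. By scaling, the solution then has bounded norm. Cut it off by $\chi(\rho/2\delta)$. For $\rho\le2\delta$, the first and second derivatives of $X_\sigma$ and $\sigma Z_i$ differ by $O(\rho)$ and $O(1)$, respectively. So, up to an error $O(\delta)$, we are left with a right side of bounded norm on $P\cap\{\rho\ge\delta/2\}$.

Solve this remaining equation on $P$. Near $p_i$, interpolate in the region $\rho\sim\sigma$ between the solution and its value at $p_i$, and extend it to the attached model by this constant. The second derivatives of $X_\sigma$ and $P$ differ by $O(\sigma^{m-1}\rho^{-m})$, so the new error has norm $O(\sigma^{b-1})$. A Neumann series now gives a right inverse $G$.

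By \eqref{eq:contract}, the contraction principle solves $\mathcal H(Gf)=0$ with $\|f\|\le C\sigma^{m-1}$. Then $V=Gf$ satisfies $|dV|\le C\sigma^{m-b}=C\sigma^{1/2}$, and its norm also controls the asymptotic planes. On the ends, the equation improves the decay $r^{2-b}$ to $r^{2-m}$. The operator $D\mathcal H(V)$ still has a right inverse, so the new model is regular. In a family, patch the approximate right inverses by a partition of unity in the parameter.
\end{proof}

We also need a version with boundary. Let $\mathbb B\subset\R^n$ be the closed unit ball. We call the second factor of $\R^N=\R^n\times\R^{N-n}$ vertical.

\begin{lemma}\label{lem:insert}
Let $Z\colon\Sigma\to\R^N$ be a regular model with a distinguished end asymptotic to $\R^n$ and of flux $F$. Let $h\in W^{2,p}(\mathbb B,\R^{N-n})$ have small norm $|h|_{2,p}$, minimal graph, and $h(0)=0$. For small $\sigma$ there is a minimal immersion of $\Sigma$, with its distinguished end truncated, such that:
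\begin{itemize}
\item[(a)] after rescaling by $1/\sigma$, its differential is within $C(|h|_{2,p}+\sigma^{1/2})$ of $dZ$;
\item[(b)] the truncated end is the graph of a function $z$ on $\{C\sigma\le|x|\le1\}$, with $z=h$ on $\partial\mathbb B$ and $z-h=O(\sigma^{n-1})$ in $\mathscr C^3(\{1/2\le|x|\le3/4\})$;
\item[(c)] the vertical part of the flux of this end is $\sigma^{n-1}\bigl(F+O(|h|_{2,p}^2+\sigma^{1/2})\bigr)$.
\end{itemize}
For fixed $\sigma$, the immersion depends continuously on $h$.
\end{lemma}

\begin{proof}
For $h=0$, repeat the preceding proof with $P=\mathbb B$ and the condition $V=0$ on $\partial\mathbb B$. The equation on $P$ is then the Dirichlet problem for the Laplacian.

For general $h$, rotate $Z$ so that its distinguished end is asymptotic to the graph of $dh(0)$. Use the exponential of a skew matrix which exchanges horizontal and vertical vectors. It changes the vertical part of $F$ by $O(|dh(0)|^2)$. Write the rotated end as a graph over $\R^n$, and use \eqref{eq:sum} for the deviations of the two graphs from $dh(0)x$.

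The $L^p$-average of $\nabla^2h$ at scale $\rho$ is $O(|h|_{2,p}\rho^{-n/p})$, and $n/p<1/2$. Hence \eqref{eq:contract} still holds. The linearization differs from the one for $h=0$ by $O(|h|_{2,p})$, so the same $G$ can be used. The contraction principle gives $\|V\|\le C\sigma^{n-1}$ and continuity in $h$. This proves (a). Interior estimates for the difference of two minimal graphs give (b). For (c), compute the flux on a sphere with $\rho\sim\sigma$.
\end{proof}

\begin{definition}\label{def:adm}
Let $X$ be an immersion of an $n$-manifold and let $E\subset\R^N$ be a linear $(n-1)$-plane. A curve $\gamma$ is {\em $\eps$-admissible for $E$} if, at each of its points, the orthogonal complement of $(X\circ\gamma)'$ in the tangent plane of $X$ is within angle $\eps$ of $E$.
\end{definition}

\begin{example}\label{ex:three}
A meridian of the $n$-dimensional catenoid is $\eps$-admissible for every $\eps>0$, with $E$ the orthogonal complement in $\R^{n+1}$ of the meridian plane. Attach a small catenoid at a point of this meridian, and distinguish its free end. The immersion $X_\sigma$ is invariant under the orthogonal group of $E$. The fixed set consists of three curves, which join the three pairs of ends, and along these curves the tangent planes contain $E$. The normal at the attaching point can make any angle $\vartheta\in(0,\pi/2]$ with the axis.

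Thus, for any such $\vartheta$ and any $\eps>0$, Lemma \ref{lem:sum} gives a regular three-ended model in $\R^{n+1}$ with the following properties. The distinguished end is asymptotic to $\R^n$, and its flux is a positive multiple of $e_{n+1}$. The other two ends are within angle $\eps$ of $(\sin\vartheta\,e_1+\cos\vartheta\,e_{n+1})^\perp$. Each pair of ends is joined by a curve which is $\eps$-admissible for $\operatorname{span}(e_2,\dots,e_n)$. Two of these curves leave along the distinguished end, in directions close to $e_1$ and $-e_1$.
\end{example}

The next proposition provides the cross-sections of the tunnels. We cannot use the catenoid there, since it can be translated without moving its ends.

\begin{proposition}\label{prop:family}
Let $2\le m<q$ and $k=m+1$. There are distinct linear $m$-planes $\Pi_0^0=\R^m,\Pi_1^0,\dots,\Pi_k^0$ in $\R^{m+1}\subset\R^q$ with the following property. For all tuples $\Pi=(\Pi_0,\dots,\Pi_k)$ of $m$-planes in $\R^q$ near $\Pi^0$ there are minimal immersions $Z_\Pi\colon\Sigma\to\R^q$ of the $m$-sphere with $k+1$ punctures, depending smoothly on $\Pi$, such that:
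\begin{itemize}
\item[(a)] on the $i$-th end,
\[
Z_\Pi(x)=I_ix+f_i\log|x|+h_i+z_i(x).
\]
The isometry $I_i\colon\R^m\to\Pi_i$ and the vectors $f_i,h_i\perp\Pi_i$ are real analytic in $\Pi$, and $f_i=0$ if $m\ge3$. The remainder $z_i$ and all its derivatives by $\partial_\Pi$ and $|x|\partial_x$ are $O(|x|^{-1/2})$.
\item[(b)] If $m\ge3$, there is no nonzero decaying Jacobi field. If $m=2$, every bounded Jacobi field comes from a translation, and $\bigcap_i\Pi_i=\{0\}$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $m\ge3$. On a catenoid in $\R^{m+1}$ with axis $e_{m+1}$ and Gauss map $\nu$, choose points $p_1,\dots,p_m$ such that $e_{m+1},\nu(p_1),\dots,\nu(p_m)$ are linearly independent. Attach catenoids of sizes $\sigma t_i$ at these points, where $1/2\le t_i\le2$. Let $F_\pm$ be the fluxes of the two old ends, and $F_1,\dots,F_m$ those of the new ends. Apply a similarity, tending to the identity as $\sigma\to0$, to keep $F_-$ fixed.

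As $\sigma\to0$, the map $(p_i,t_i)_i\mapsto(\sigma^{1-m}F_i)_i$ converges uniformly to a nonzero multiple of $(t_i^{m-1}\nu(p_i))_i$, which is a local diffeomorphism. By degree theory, its image has interior for small $\sigma$. Fix such a $\sigma$ and add the ambient similarities to the parameters. By Sard's theorem, the map to $(F_-,F_1,\dots,F_m)$ is a submersion at some model $Z$ no two of whose fluxes are parallel. Thus Jacobi fields in $\Xc$ realize every variation of the $m+2$ fluxes with sum zero. The fluxes span $\R^{m+1}$, so any variation of their directions can be balanced by varying their lengths. Hence Jacobi fields realize arbitrary linear parts on the ends.

They also realize arbitrary constant parts. Write the asymptotic planes as $\{\ip{\cdot}{\nu_i}=\lambda_i\}$. The $m+2$ vectors $(\nu_i,\lambda_i)$ are close to $(\pm e_{m+1},\lambda)$ with $\lambda>0$ and to vectors of the form $(\nu(p_i),*)$. They are therefore independent, and the translations and the dilation give all constants. Since $Z$ is regular, it follows that $L$ maps the decaying fields onto $\Yc$. As its index is zero, it is an isomorphism, and this remains true in $\R^q$. Now rotate each end separately, using cutoff functions, and correct the result by a decaying field with the analytic implicit function theorem. This gives (a) and (b).

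Let $m=2$; here we follow the deformation theory of \cite{PR}. The Jorge--Meeks surface with four catenoidal ends \cite{JM} has Gauss map $\zeta^3$. Its bounded Jacobi functions solve $\Delta u+2u=0$ on the triple cover of the round sphere branched at the poles. By separation of variables, they come from translations.

Consider any sphere with four catenoidal ends in $\R^q$ whose bounded Jacobi fields come from translations. Let $L$ act from fields of the form $\mathrm{const}+O(r^{-1/2})$ on each end to fields $O(r^{-5/2})$. Conformal compactification shows that its kernel and cokernel are given by the translations. For nearby planes $\Pi_i$ and fluxes $F_i\perp\Pi_i$, change the leading terms of the ends to $I_ix+(F_i/2\pi)\log|x|$. The mean curvature is then $O(r^{-3})$. The analytic implicit function theorem gives a correction $\mathrm{const}+O(r^{-1/2})$ after which the projected mean curvature is $\chi_0a^\perp$, where $\chi_0\ge0$ is a fixed bump function of large support and $a\in\R^q$. Since $\int H=\sum F_i$, we have $a=0$ whenever $\sum F_i=0$. The condition on bounded Jacobi fields persists, by upper semicontinuity of the dimension of the kernel.

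Apply this first in $\R^3$ to obtain fluxes which span $\R^3$; no two of them are then parallel. For nearby planes in $\R^q$, the sum map $\bigoplus\Pi_i^\perp\to\R^q$ is onto. So $\bigcap\Pi_i=\{0\}$, and balanced fluxes can be chosen analytically in $\Pi$. A second application gives the family.
\end{proof}

Let $\mathscr V_\Pi$ be the span of the $L^2$-eigenfields of $-L$ on $Z_\Pi$ with negative eigenvalues.

\begin{lemma}\label{lem:coercive}
For $\Pi$ near $\Pi^0$, the space $\mathscr V_\Pi$ has constant finite dimension, its elements decay exponentially, and the corresponding eigenvalues stay away from $0$. If $0<\kappa\le1/2$, $r_0$ is large, and $w\perp\mathscr V_\Pi$ is supported in $\{r\le r_0\}$, then
\[
Q(w):=-\int\ip{Lw}{w}\ge c_\kappa\int(r/r_0)^\kappa\bigl(|\nabla w|^2+r^{-2}|w|^2\bigr).
\]
\end{lemma}

\begin{proof}
Complete the compactly supported fields in the norm $|w|_*^2=\int|\nabla w|^2+r^{-3}|w|^2$. Then $Q$ is a compact perturbation of $|\cdot|_*^2$, and it depends continuously on $\Pi$. By Proposition \ref{prop:family}(b), its null space is zero if $m\ge3$ and consists of the translations if $m=2$. Since the nullity is constant, so is the index. This gives the first assertions; the exponential decay holds because the potential tends to zero. Moreover, $Q$ is coercive on $\mathscr V_\Pi^\perp$ modulo the null space. For $m\ge3$, Hardy's inequality completes the proof.

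For $m=2$ write $w=a^\perp+w_1$ with $a\in\R^q$ and $|w_1|_*^2\le CQ(w)$. The mean of $|w_1|$ on the circles $r=r_0$ is at most $C(\log r_0)^{1/2}|w_1|_*$. Since $w$ vanishes on these circles and $\bigcap\Pi_i=\{0\}$, we get $|a|^2\le CQ(w)\log r_0$. As $\nabla a^\perp=O(r^{-2})$,
\[
\int(r/r_0)^\kappa|\nabla w|^2\le C|w_1|_*^2+Cr_0^{-\kappa}|a|^2\le C_\kappa Q(w).
\]
Finally, use Hardy's inequality $\int r^{\kappa-2}|w|^2\le C_\kappa\int r^\kappa|\nabla w|^2$.
\end{proof}

\section{Balancing the mean curvature by planar ends}\label{sec:ends}

Let $X\colon W\to\R^N$ be an immersion of a compact $n$-manifold without closed components. Let $U\subset W$ be an open set containing $\partial W$ and the support of $H=H(X)$. For $d>0$, choose a maximal $4d$-separated subset $\{p_i\}$ of $\{x\in U:\dist(x,\partial W)\ge2d\}$. Choose a unit normal $\nu_i$ at $p_i$, in the direction of $H(p_i)$ if this vector is nonzero.

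Fix a finite list of regular $n$-dimensional models in $\R^N$, each with a distinguished end of nonzero flux. For each $i$, let $Z_i\colon\Sigma_i\to\R^N$ be any congruent copy of one of them whose distinguished end is asymptotic to $dX(T_{p_i}W)$ and has flux in the direction $\nu_i$.

\begin{proposition}\label{prop:ends}
Let $\eps>0$ and let $d$ be small enough. Replace the ball $B_i\subset W$ of radius $\eps d$ about each $p_i$ by $\Sigma_i$, with its distinguished end truncated. The interior of the resulting manifold has a minimal immersion such that:
\begin{itemize}
\item[(a)] outside the $B_i$ it is $\eps$-close to $X$ in $\mathscr C^1$, and at distance at least $2d$ from the $p_i$ it is a normal graph over $X$;
\item[(b)] on $\Sigma_i$, after rescaling, its differential is $\eps$-close to $dZ_i$.
\end{itemize}
\end{proposition}

\begin{proof}
We first solve $\Ac(u)=S$ for sources $S$ which are bounded and weakly close to $H$. Enlarge $W$ to $W^+$. Extend $S-H$ by zero, and extend $\Nc$ by cutting off $\Nc_0$ and $\Nc_1$ outside $W$. By unique continuation, the cokernel of the Dirichlet problem for $L$ on $W^+$ is spanned by smooth fields supported outside $W$. Hence there is an operator $G$, bounded from $L^p$ to $W^{2,p}$ and from $W^{-1,p}$ to $W^{1,p}$, with $LGf=f$ on $W$.

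For a large constant $C_1$ and a small $\eps_1\ll\eps$, let $\mathscr S$ be the closed convex set of continuous normal fields $S$ on $W$ with
\[
|S|\le C_1,\qquad \|S-H\|_{W^{-1,p}}\le C_1\eps_1^2 .
\]
On the set $\mathscr B=\{\|u\|_{W^{2,p}}\le C_2,\ \|u\|_{\mathscr C^1}\le\eps_1\}$ we have, by \eqref{eq:A},
\begin{align*}
\|\Nc(u)-\Nc(v)\|_{W^{-1,p}}&\le C\eps_1\|u-v\|_{W^{1,p}},\\
\|\Nc(u)-\Nc(v)\|_{L^p}&\le C\eps_1\|u-v\|_{W^{2,p}}+CC_2\|u-v\|_{\mathscr C^1}.
\end{align*}
Choose $C_2$ large in terms of $C_1$, and then $\eps_1$ small. For $S\in\mathscr S$ and $u\in\mathscr B$, the field $G(S-H-\Nc(u))$ has $W^{2,p}$ norm at most $C_2$ and $W^{1,p}$ norm $O(\eps_1^2)$. By interpolation, its $\mathscr C^1$ norm is $O(\eps_1^{2-2n/p})\le\eps_1$. So we have a self-map of $\mathscr B$, which is a contraction for the $W^{1,p}$ norm. Its fixed point $u=u(S)$ solves $\Ac(u)=S$ on $W$. The two inequalities show that $u(S)\in W^{2,p}$ depends continuously on $S$.

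Next we define a new source $S'$ from $u$. Assign each point of $U$ to a nearest $p_i$. This divides $U$ into cells $U_i$ of diameter $O(d)$. Put $F_i=\operatorname{vol}(U_i)H(p_i)$, or $F_i=d^{n+1}\nu_i$ if $H(p_i)=0$. Write $X+u$ as a graph over the disc of radius $d$ in the tangent plane of $X$ at $p_i$. Rescale it to the graph of a function $y_i$ on $\mathbb B$. Modulo constants, the $W^{2,p}$ norm of $y_i$ is $O(\eps_1+d^{1-n/p})$. By the implicit function theorem there is a minimal graph $h_i$ with the same boundary values and a bound of the same order.

Apply Lemma \ref{lem:insert} to $Z_i$ and $h_i$, after a vertical translation. Choose the scale $\sigma_i$ so that the distinguished end of $d\sigma_iZ_i$ has flux $F_i$; thus $\sigma_i^{n-1}=O(d)$. With $z_i$ from that lemma, set
\[
\tilde z_i=h_i+(1-\chi(|x|))(z_i-h_i).
\]
Let $\Mc$ be the minimal surface operator for graphs, in divergence form. Then $\Mc(\tilde z_i)=O(d)$ is supported in $\{1/2\le|x|\le3/4\}$, and its integral is the vertical flux of $z_i$.

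Over the disc we have $\Ac(u)\,d\mathrm{vol}=d^{n-1}J_i\Mc(y_i)\,dx$. Here $J_i$ is a linear isomorphism from the vertical space to the normal space of $X$. It depends on the $1$-jet of $u$ and equals the identity up to $O(d)$. Define $S'\,d\mathrm{vol}=d^{n-1}J_i\Mc(\tilde z_i)\,dx$ over the discs, and $S'=0$ elsewhere.

Then $|S'|\le C$. By Lemma \ref{lem:insert}(c), the integral of $S'$ over the $i$-th disc differs from $\int_{U_i}H$ by at most $(C\eps_1^2+o(1))d^n$ as $d\to0$. The Poincar\'e inequality on balls of radius $O(d)$ gives $\|S'-H\|_{W^{-1,p}}\le C\eps_1^2+o(1)$. These constants $C$ do not depend on $C_1$. Hence $S\mapsto S'$ is a continuous self-map of $\mathscr S$ if $C_1$ is large and $d$ is small. For fixed $d$, its range is bounded in a H\"older norm. Schauder's theorem gives a fixed point.

At the fixed point, $X+u$ is minimal outside the discs, and $\Mc(y_i)=\Mc(\tilde z_i)$. The functions $y_i$ and $\tilde z_i$ have the same boundary values and small gradients, and the area integrand is strictly convex for small gradients. Thus $y_i=\tilde z_i$, and in particular $y_i=z_i$ for $|x|\ge3/4$. So $X+u$ fits together with the immersions of Lemma \ref{lem:insert}. Part (a) of that lemma gives the stated estimates.
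\end{proof}

\section{A Riemann--Hilbert deformation of minimal cylinders}\label{sec:cyl}

In this section we construct minimal cylinders through a given arc whose sides are far from the arc. The important point is that their accuracy is exponential in a parameter $j$, while their geometry degenerates only polynomially.

Let $c\colon[-\ell,\ell]\to\R^N$ be a real analytic arc of unit speed. Let $T(s)\ni c'(s)$ be an analytic family of $n$-planes which contain a fixed $(n-2)$-plane $E'$, with $c'(s)\notin E'$. Let $\bar c$ be the projection of $c$ to $E'^\perp$, and let $J$ be a rotation by $\pi/2$ in $T(s)\cap E'^\perp$. The null vector $\Phi=\bar c'-\imath J\bar c'$ extends holomorphically near $[-\ell,\ell]$. Bj\"orling's formula $B(\zeta)=\bar c(0)+\Re\int_0^\zeta\Phi$ gives a minimal surface. The cylinder $P_\infty=B\times E'$ contains $c$ and has tangent planes $T(s)$ along it.

Let $\xi,\omega,\mu\in E'^\perp$ be orthonormal and put $\theta=\xi+\imath\omega$. Using the complex bilinear product, assume that $\Psi=\ip\Phi\theta$ satisfies $|\Psi|>c_0>0$ on $[-\ell,\ell]$. Fix $R_1>0$ and a small $\eta>0$. For large real $j$ set
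\begin{gather*}
g=4(R_1j)^{1/2}e^{-j\eta}\,\Psi^{-1/2}\cos j\zeta,\qquad
\Phi_j=\Phi+g\bigl(\Psi\mu-\ip\Phi\mu\theta\bigr)-\tfrac12g^2\Psi\theta,\\
B_j(\zeta)=\bar c(0)+\Re\int_0^\zeta\Phi_j,\qquad P_j=B_j\times E'.
\end{gather*}
Here $\Re\zeta$ ranges over a neighborhood of $[-\ell,\ell]$, $|\Im\zeta|<\eta+1/j$, and the last factor is restricted to a fixed large ball. This is a version on a strip of the deformation in \cite{AF}.

\begin{lemma}\label{lem:cyl}
The map $P_j$ is a minimal immersion, and the metric of $B_j$ is at least $\frac14c_0^2|d\zeta|^2$. Each derivative of $P_j$ is bounded by a power of $j$. On $\{|\Im\zeta|\le\eta/2\}$, $P_j$ converges to $P_\infty$ exponentially fast with all derivatives. On the whole domain,
\begin{equation}\label{eq:RH}
B_j(\zeta)=B(\zeta)-2R_1e^{-2j\eta}\,\Re(\theta\sin2j\zeta)+O(j^{-1/2}).
\end{equation}
\end{lemma}

\begin{proof}
The vector $\Psi\mu-\ip\Phi\mu\theta$ is orthogonal to $\Phi$ and $\theta$, and its square is $\Psi^2$. Hence $\ip{\Phi_j}{\Phi_j}=0$ and $\ip{\Phi_j}\theta=\Psi$. This gives the first statement. The next two follow from $|g|\le Cj^{1/2}e^{-j(\eta-|\Im\zeta|)}$ and the analogous bounds for derivatives. For \eqref{eq:RH}, integrate along the real axis and then vertically. The term linear in $g$ contributes $O(j^{-1/2})$, and the quadratic term is integrated explicitly.
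\end{proof}

By a {\em sheet} $P$ we mean either $P_j$, or a fixed compact minimal immersion without closed components which is crossed by an embedded arc. Let $T_\delta$ be the tube of radius $\delta\ll\eta$ about the arc. Let $P^\circ\Subset P$ be obtained by shrinking the domain by a fixed small amount; at the edges $|\Im\zeta|=\eta+1/j$ we shrink by a fixed fraction of $1/j$. In the next lemma all norms are $L^2$ norms. The duality argument in (b) is the usual one for quantitative Runge theorems; cf.\ \cite{RS}.

\begin{lemma}\label{lem:sheet}
There are constants $C,C_1$ such that the following hold for all large $j$ and all $0<t<1$.
\begin{itemize}
\item[(a)] Let $L'$ be a second order operator on $P\setminus T_{\delta/8}$ with scalar principal part. Suppose that the coefficients of $L'-L$ and their derivatives are $O(j^{-\infty})$. If $v$ vanishes outside $P^\circ$, then
\[
\|v\|_{P\setminus T_{\delta/4}}\le Ct^{-C_1}\|L'v\|_{P\setminus T_{\delta/8}}+t\|v\|_{T_{\delta/4}\setminus T_{\delta/8}}.
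\]
\item[(b)] If $f$ vanishes on $T_{\delta/4}$, then $Lu=f$ has a solution on $P^\circ$ with $\|u\|\le Ct^{-C_1}\|f\|$ and $\|u\|_{T_{\delta/8}}\le Ct\|f\|$.
\end{itemize}
\end{lemma}

\begin{proof}
We claim that compactly supported fields satisfy
\begin{equation}\label{eq:apriori}
\|v\|\le C\|Lv\|,
\end{equation}
uniformly in $j$. On a fixed sheet this follows from compactness and unique continuation. On $P_j$, let $x_1$ be a linear coordinate on $E'$; it exists because $n\ge3$. Since $[L,x_1\partial_1]=2\partial_1^2$, we have
\[
\|\partial_1v\|^2=-\ip{Lv}{x_1\partial_1v+v/2}.
\]
Together with Poincar\'e's inequality in $x_1$, this proves \eqref{eq:apriori}. Elliptic estimates on $P_j$ lose only powers of $j$. So \eqref{eq:apriori} also holds for $L'$ on fields supported outside $T_{\delta/8}$.

Let $D=P\setminus\overline T_{\delta/8}$ and $D'=P^\circ\setminus T_{\delta/4}$. On $P_j$, intersect these sets with $\{|\Im\zeta|<\eta/2\}$ and $\{|\Im\zeta|<2\eta/5\}$, respectively. The coefficients of $L'$ are uniformly smooth on $D$, and $v$ vanishes on a fixed open subset of each component of $D$. We use the three-ball inequality. It follows from local Carleman estimates (see \cite{LL}), and so it holds for systems with scalar principal part. Applied along finitely many chains of balls, it gives
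\[
\|v\|_{D'}\le Ct^{-C_1}\|L'v\|_D+t\|v\|_D.
\]
On $P_j$, also apply \eqref{eq:apriori} to $v$ times a cutoff which vanishes for $|\Im\zeta|\le\eta/4$ and equals $1$ for $|\Im\zeta|\ge\eta/3$. With Caccioppoli's inequality, this gives
\[
\|v\|_{\{|\Im\zeta|>\eta/3\}}\le C\bigl(\|L'v\|_{P\setminus T_{\delta/8}}+\|v\|_{D'}\bigr).
\]
Replace $t$ by a small multiple of $t$ and absorb. This proves (a).

By (a) and \eqref{eq:apriori}, fields with compact support in $P^\circ$ satisfy
\[
\|v\|_{P\setminus T_{\delta/4}}\le Ct^{-C_1}\|Lv\|_{P\setminus T_{\delta/8}}+Ct\|Lv\|_{T_{\delta/8}}.
\]
The Hahn--Banach theorem, applied to the functional $Lv\mapsto\ip fv$, gives (b).
\end{proof}

\section{Drilling a minimal submanifold along an arc}\label{sec:drill}

\begin{theorem}\label{th:drill}
There are constants $\eps_0,C_0>0$, depending only on $n$ and $N$, with the following property. Let $X\colon W\to\R^N$ be a minimal immersion of a compact $n$-manifold. Let $\gamma\subset W$ be an embedded arc which meets $\partial W$ exactly at its endpoints, and transversely. Assume that $\gamma$ is $\eps_0$-admissible for $E$. Let $\mu\perp E$ be a unit vector, let $U$ be a tubular neighborhood of $\gamma$, and let $R,\eps>0$.

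Then there are a domain $W'\subset W$, obtained by removing tubes about finitely many arcs parallel to $\gamma$ in $U$, a minimal immersion $X'\colon W'\to\R^N$, and a map $\varpi\colon W'\to W$. They satisfy the following, where $D=X'-X\circ\varpi$:
\begin{itemize}
\item[(a)] On $W\setminus U$, $\varpi$ is the identity and $X'$ is as close to $X$ in $\mathscr C^\infty$ as desired. Moreover, $\varpi(W'\cap U)\subset U$, and $\varpi$ is $C_0$-Lipschitz for the induced metrics.
\item[(b)] $|\ip D\mu|<\eps$ and $|D|\le C_0(R+\diam X(\gamma))$.
\item[(c)] At each $x\in\partial W'$, either $|D(x)|>R$, or both $\dist(\varpi(x),\partial W)<\eps$ and $\dist(D(x),E)<\eps$.
\item[(d)] $X'$ extends to a smooth immersion over the removed tubes.
\end{itemize}
\end{theorem}

The proof occupies this section. We put $m=n-1$ and use the family $Z_\Pi$ of Proposition \ref{prop:family} with $q=N-1$.

\subsection{The sheets}
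Minimal immersions are real analytic. After a small perturbation of $\gamma$, we may assume that $c=X\circ\gamma\colon[-\ell,\ell]\to\R^N$ is analytic and has unit speed. Let $T_0(s)$ be the tangent plane of $X$ at $\gamma(s)$. Choose a unit vector $\omega$ orthogonal to $E$ and $\mu$. There is an analytic unit normal field $\nu(s)$ such that $\omega$ is within $O(\eps_0)$ of $\operatorname{span}(c',\nu)$. This is clear in codimension one. In higher codimension, approximate the normal part of $\omega$ by a nowhere vanishing normal field.

Identify $\R^m$ with $E$. Choose analytic isometries $\Theta_s\colon\R^{N-1}\to c'(s)^\perp$ which map $E$ onto $T_0(s)\cap c'(s)^\perp$, are $O(\eps_0)$-close to the identity on $E$, and map $e_{m+1}$ to $\nu(s)$. For $1\le i\le k$, put $E_i=\Pi_i^0\cap E$ and write
\[
\Pi_i^0=E_i\oplus\R(\cos\alpha_i\,\xi_i+\sin\alpha_i\,e_{m+1}),
\]
where $\xi_i$ is a unit vector in $E\cap E_i^\perp$ and $\sin\alpha_i\ne0$. Set
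\[
T_i(s)=E_i\oplus\operatorname{span}\bigl(c'(s),\ \cos\alpha_i\,\xi_i+\sin\alpha_i\,\nu(s)\bigr).
\]
For $0\le i\le k$, the planes $\Pi_i(s)=T_i(s)\cap c'(s)^\perp$ are $O(\eps_0)$-close to $\Theta_s\Pi_i^0$. So for small $\eps_0$ we can define $Z_s=\Theta_sZ_{\Theta_s^{-1}\Pi(s)}$. On its $i$-th end,
\[
Z_s(x)=I_i(s)x+f_i(s)\log|x|+h_i(s)+z_i(s,x),
\]
with $I_i,f_i,h_i$ analytic and $f_i,h_i\perp T_i$.

For $i\ge1$, apply Section \ref{sec:cyl} to $T_i$, $E_i$ and $\theta=\xi_i+\imath\omega$. Write $\omega=\cos\vartheta\,c'+\sin\vartheta\,\nu+O(\eps_0)$. Then
\[
|\Psi|=|\sin\alpha_i\sin\vartheta+\imath(\cos\vartheta-\cos\alpha_i)|+O(\eps_0)=1-\cos\alpha_i\cos\vartheta+O(\eps_0).
\]
This exceeds a constant $c_0(n,N)>0$ if $\eps_0$ is small. Take $R_1=2(R+\diam X(\gamma))$, and take $\eta$ small in terms of $\eps$.

Let $\tau\to0$ be the size of the neck. Choose $j=(\log\tau)^2+O(1)$ with
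\begin{equation}\label{eq:phase}
2j\ell\in\pi/2+\pi\mathbb Z.
\end{equation}
Denote the resulting cylinders by $P^1,\dots,P^k$, and let $P^0$ be a slight extension of $X$. Quantities which are exponentially small in $j$ are $O(\tau^\infty)$, and we suppress them. Powers of $j$ are $O(\tau^{-\kappa})$ for every $\kappa>0$, while positive powers of $\tau$ are $O(j^{-\infty})$.

\subsection{The approximate solution}
On each sheet use Fermi coordinates $(s,y)$ about the arc, so that $P^i(s,y)=c(s)+I_i(s)y+O(|y|^2)$. For the cylinders these are the coordinates of $P_\infty$. Fix a small $\delta$. Let $T$ be the product of the $s$-interval with $\{r\le\delta/\tau\}\subset\Sigma$. Remove a thin tube from each sheet, and glue the rest to the $i$-th end of $T$ by $y=\tau x$. Call the resulting manifold $M_\tau$. Put $\rho=\tau r$ on $T$, and extend $\rho$ as a function comparable to $\delta$.

We start with the arc and the sheets slightly larger than needed, and we shrink them finitely many times as in Lemma \ref{lem:sheet}. All estimates are interior ones. On $T$, estimates are understood to hold also for all derivatives by $\partial_s$ and $\rho\nabla$, where $\nabla$ acts in the cross-section $\tau Z_s$. Outside $T$ they hold for all coordinate derivatives. We write $\Oc(\tau^\alpha)$ for a quantity which is $O(\tau^{\alpha-\kappa})$ in this sense for every $\kappa>0$.

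Near the arc, each sheet carries a Jacobi field
\begin{equation}\label{eq:J}
J_i=U_i\log(|y|/\tau)+V_i,\qquad U_i(s,0)=f_i(s),\quad V_i(s,0)=h_i(s),
\end{equation}
with $U_i,V_i$ analytic and independent of $\tau$. For $m\ge3$ take $U_i=0$ and use the Cauchy--Kovalevskaya theorem. For $m=2$ we have
\[
L(U\log|y|^2)=(LU)\log|y|^2+|y|^{-2}\bigl(4\nabla_{y\cdot\partial_y}U+(\Delta|y|^2-4)U\bigr).
\]
Since $\Delta|y|^2-4=O(|y|)$, radial integration gives an analytic field $U^0$, equal to $f_i$ on the arc, for which the last bracket vanishes. Put $y_\pm=y_1\pm\imath y_2$. On the arc, the principal part of $L$ is $\partial_s^2+4\partial_{y_+}\partial_{y_-}$. So the Goursat problem $LU=0$, $U=U^0$ on $\{y_+y_-=0\}$, has a unique analytic solution $U_i$. This is \cite[Theorem 5.1.1]{Ho} after rescaling $y$; its proof applies unchanged to systems. As $U_i-U^0$ is divisible by $|y|^2$, the field $L(U_i\log|y|)$ is analytic. The Cauchy--Kovalevskaya theorem now gives $V_i$.

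Off the arc, the field $L(\chi(|y|/\delta)J_i)$ is supported in $\{\delta/2\le|y|\le3\delta/4\}$. Fix $0<a\le1/6$ with $C_1a\le1/4$, where $C_1$ is from Lemma \ref{lem:sheet}. Part (b) of that lemma, with $t=\tau^a$, gives a field $u_i$ such that $\chi(|y|/\delta)J_i+u_i$ is a Jacobi field off the arc. By elliptic estimates, $u_i=\Oc(\tau^{-1/4})$ everywhere and $u_i=\Oc(\tau^a)$ for $|y|\le\delta/10$. On the $i$-th sheet define
\[
X_\tau=P^i+\tau\chi(|y|/\delta)\bigl(J_i+z_i(s,y/\tau)\bigr)+\tau\bigl(1-\chi(10|y|/\delta)\bigr)u_i.
\]
On $T$ this differs from $c(s)+\tau Z_s$ by $O(\rho^2)$. Cut off the difference where $\rho\sim\tau$. We obtain an immersion $X_\tau\colon M_\tau\to\R^N$ with
\begin{equation}\label{eq:inner}
X_\tau=c(s)+\tau Z_s+O(\rho^2)\quad\text{on }T.
\end{equation}
For small $\tau$ the constants here do not depend on $\delta$.

By \eqref{eq:inner}, $\rho^2H(X_\tau)=O(\rho^2)$. We use this for $\rho\le\tau^{2/3}$. For $\rho\ge\tau^{2/3}$ we expand about the sheet. The remainder $z_i$ contributes $O(\tau(\tau/\rho)^{1/2})$ to $\rho^2H$, the cutoff of $u_i$ contributes $\Oc(\tau^{1+a})$, and the nonlinear terms contribute $\Oc(\tau^2/\rho+\tau^{3/2})$. Hence
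\begin{equation}\label{eq:error}
\rho^2H(X_\tau)=\Oc(\tau^{1+a}).
\end{equation}

\subsection{The Jacobi operator on the tube}
A {\em small perturbation} is an immersion $X_\tau+u$, where $u$ is normal to $X_\tau$ and $u=\Oc(\tau^{1+\beta})$ for some $\beta>0$. Its metric on $T$ satisfies $g^{ss}=1+O(\rho)$ and $g^{sa}=O(\rho)$. For the second estimate, note that $\ip{c'}u=O(\rho|u|)$. Trivialize the normal bundle in the $s$-direction by parallel transport, and write $v'=\partial_sv$. The quadratic form of $-L$ on $T$ is
\[
Q(v)=\int\bigl[(v',v')_s+2\mathsf B_s(v',v)+Q_s(v)\bigr]ds.
\]
Here $(\cdot,\cdot)_s$ is the $L^2$ product on the cross-section with density $g^{ss}\sqrt{\det g}$, the form $Q_s$ contains no $s$-derivatives, and $|\mathsf B_s(v_1,v_2)|\le C\int\rho|v_1||\nabla v_2|$. We impose the Dirichlet condition at $\rho=\delta$. Put
\[
N_\kappa(v)^2=\int(\rho/\delta)^\kappa\bigl(|\nabla v|^2+\rho^{-2}|v|^2\bigr),\qquad
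\En(v)^2=\int\bigl[(v',v')_s+N_0(v)^2\bigr]ds,
\]
where the first integral is over the cross-section.

By \eqref{eq:inner}, $Q_s$ differs from the form of $\tau Z_s$ by at most $C\delta N_{1/2}^2+\tau^{\beta/2}N_0^2$. Apply Lemma \ref{lem:coercive} with the exponents $1/2$ and $\kappa<\beta/2$. For small $\delta$ and $\tau$ we get
\begin{equation}\label{eq:Qs}
Q_s\ge cN_{1/2}^2+c_\kappa N_\kappa^2
\end{equation}
on the fields orthogonal to the negative eigenspace $\mathscr V$ of $Z_s$. Cut-off elements of $\mathscr V$ serve as test fields. So, by the min-max principle, $Q_s$ has exactly $\dim\mathscr V$ nonpositive eigenvalues with respect to $(\cdot,\cdot)_s$, and they are comparable to $-\tau^{-2}$.

After rescaling by $1/\tau$ there is a uniform spectral gap. The Riesz projection therefore gives an orthonormal basis $\phi_l(s)$ of this eigenspace which is smooth in $s$. The rescaled fields $\tau^{m/2}\phi_l$ and all their derivatives are $O(e^{-cr})$. Call a field {\em transverse} if it is orthogonal to the $\phi_l(s)$ for every $s$.

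\begin{lemma}\label{lem:tube}
For a small perturbation, $\kappa>0$, and small $\tau$, the following hold.
\begin{itemize}
\item[(a)] $Q(w)\ge c\tau^\kappa\En(w)^2$ for every transverse $w\in H^1_0(T)$.
\item[(b)] $\En(v)\le C\tau^{-1}\|Lv\|_{L^2}$ for every $v$ with compact support in $T$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) In a cross-section write $w=w_0+\phi$, with $w_0\perp\mathscr V$ and $\phi\in\operatorname{span}\phi_l$. Then $Q_s(w)=Q_s(w_0)-Q_s(\phi)$, and $-Q_s(\phi)\ge cN_0(\phi)^2$. So \eqref{eq:Qs} holds for $w$. The mixed term is at most $C\delta(w',w')_s^{1/2}N_{1/2}(w)$ and can be absorbed. Finally, $N_\kappa^2\ge c\tau^\kappa N_0^2$.

(b) Write $v=\phi+w$, with $w$ transverse and $\phi=\sum b_l(s)\phi_l$. Then $\En(\phi)^2$ is comparable to $\int|b'|^2+\tau^{-2}|b|^2$. The form $Q_s$ does not couple $\phi$ and $w$. Differentiating $(\phi_l,w)_s=0$ gives $|(\phi_l,w')_s|\le C\tau N_0(w)$, because $\phi_l$ is concentrated where $\rho\sim\tau$. The other coupling terms are bounded by $C\tau(|b'|+|b|)N_0(w)$ and $C|b|(w',w')_s^{1/2}$. Thus
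\begin{equation}\label{eq:coupling}
|Q(\phi,w)|\le C\tau\En(\phi)\En(w)
\end{equation}
for all fields of these two types. Put $f=Lv$. Testing with $w$ and using (a) gives
\begin{equation}\label{eq:w}
\tau^{1/2}\En(w)\le C\bigl(\|f\|+\tau\En(\phi)\bigr).
\end{equation}

Testing with combinations of the $\phi_l$ and using \eqref{eq:coupling} gives a system
\[
b''+A_1b'+A_0b+\tau^{-2}\Lambda b=\tau^{-1}g_0+g_1',\qquad
\|g_0\|_{L^2}+\|g_1\|_{L^2}\le C\bigl(\|f\|+\tau\En(w)\bigr).
\]
Here $\Lambda(s)$ is symmetric and uniformly positive definite, and $A_0,A_1,\Lambda,\Lambda'$ are bounded. Since $b$ vanishes near the initial point of the interval, we can treat this as an initial value problem for $b$ and $b'-g_1$. Gronwall's inequality for the energy $|b'-g_1|^2+\tau^{-2}\ip{\Lambda b}b$ yields
\[
\En(\phi)\le C\tau^{-1}\bigl(\|g_0\|+\|g_1\|\bigr)\le C\bigl(\tau^{-1}\|f\|+\En(w)\bigr).
\]
Together with \eqref{eq:w}, this proves (b).
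\end{proof}

The loss in (b) comes from oscillations of frequency $1/\tau$ along the arc. For data which are smooth in $s$ it can be avoided.

\begin{lemma}\label{lem:approx}
Let $L$ be the Jacobi operator of $X_\tau$, and let $0<a'<1$. If $\rho^2f=\Oc(1)$, then there is a normal field $u=\Oc(\tau^{-C_1a'})$ with $\rho^2(Lu-f)=\Oc(\tau^{a'})$.
\end{lemma}

\begin{proof}
Since $m\ge2$, we have $\|\rho f\|_{L^2(T)}=\Oc(1)$. By Lemma \ref{lem:tube}(a) and the Lax--Milgram theorem, there is a transverse $w\in H_0^1(T)$ with
\[
\En(w)=\Oc(1),\qquad Lw=f+f_1,\qquad f_1=g^{ss}\sum c_l(s)\phi_l .
\]
Locally in $s$, the spectral projections identify the spaces of transverse fields. These identifications and their $s$-derivatives are bounded for $N_0$. We can therefore take difference quotients in $s$, with cutoffs. This gives $\En(\partial_s^lw)=\Oc(1)$ for every $l$ on a shorter interval.

Test the equation with $\phi_l$. The term $Q_s(\phi_l,w)$ vanishes, so $c_l$ is controlled by $f$ and by $w,w',w'',\rho\nabla w,\rho\nabla w'$ near the core. Elliptic estimates at scale $\rho$ in the cross-sections now give $w=\Oc(\rho^{1-m/2})$. For $m=2$ this says that $w=\Oc(1)$.

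Let $m\ge3$ and suppose that $w=\Oc(\rho^{-\lambda})$ with $0<\lambda<m-2$. Then $\rho^2f_1=\Oc(1+\rho^{2-\lambda})$. Let $L_s$ be the Jacobi operator of $\tau Z_s$. By \eqref{eq:inner}, $\rho^2(L-L_s)$ is an operator in $\partial_s$ and $\rho\nabla$ with coefficients $O(\rho)$. Hence $\rho^2L_sw=\Oc(1+\rho^{1-\lambda})$, and the same holds after cutting off $w$ near $\rho=\delta$. By Proposition \ref{prop:family}(b), $L_s$ is invertible for all decay rates in $(0,m-2)$. So $\lambda$ can be replaced by $\max(\lambda-1,\kappa)$, for any small $\kappa>0$. The $s$-derivatives are treated by induction on their order. After finitely many steps we have $w=\Oc(1)$.

It follows that $\rho^2f_1=\Oc(e^{-cr})$. Inverting $Q_s$ on the span of the $\phi_l$, we find a field $\phi=\Oc(e^{-cr})$ in this span with $\rho^2(L\phi+f_1)=\Oc(\tau)$. Thus $\chi(\rho/\delta)(w+\phi)$ solves the equation up to such an error and a remainder $\Oc(1)$ supported in $\{\rho\ge\delta/2\}$. On each sheet, remove this remainder by Lemma \ref{lem:sheet}(b) with $t=\tau^{a'}$, and multiply the solution by $1-\chi(10|y|/\delta)$. The cutoff causes an error $\Oc(\tau^{a'})$. The difference between $L$ and the Jacobi operator of the sheet causes an error $\Oc(\tau^{3/4-C_1a'})$. This proves the lemma for $(C_1+1)a'\le3/4$. The general case follows by iteration.
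\end{proof}

\subsection{The exact solution}
If $u,v=\Oc(\tau^{1+\beta})$ and $u-v=\Oc(\tau^\alpha)$, then scaling shows that $\rho^2(\Nc(u)-\Nc(v))=\Oc(\tau^{\alpha+\beta})$. Choose $a'=a/(2C_1+1)$ and $\beta=a-C_1a'$. Start from \eqref{eq:error} and apply Lemma \ref{lem:approx} repeatedly. An error $\Oc(\tau^\alpha)$, with $\alpha\ge1+a$, is corrected by a field $\Oc(\tau^{\alpha-C_1a'})$, and the new error is $\Oc(\tau^{\alpha+a'})$. Hence for every $\alpha$ there is a small perturbation $Y$ with $H(Y)=\Oc(\tau^\alpha)$.

Now let $L$ and $\Nc$ refer to $Y$, and let $v$ have compact support in $M_\tau$. By Lemma \ref{lem:tube}(b) and Caccioppoli's inequality,
\[
\|v\|_{\{\rho\le\delta/2\}}\le C\tau^{-1}\bigl(\|Lv\|+\|v\|_{\{\rho\ge\delta/4\}}\bigr).
\]
By Lemma \ref{lem:sheet}(a) with $t=\tau^2$,
\[
\|v\|_{\{\rho\ge\delta/4\}}\le C\tau^{-2C_1}\|Lv\|+C\tau^2\|v\|_{\{\rho\le\delta/2\}}.
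\]
Therefore $\|v\|\le C\tau^{-2C_1-1}\|Lv\|$. By duality, $L$ has a right inverse $G$ on $L^2$ with this bound.

Let $\chi_1$ be a cutoff which equals $1$ on the slightly smaller domain that we need. By interior Schauder estimates, $G$ maps $\mathscr C^{0,1/2}$ to $\mathscr C^{2,1/2}(\operatorname{supp}\chi_1)$ with norm $O(\tau^{-C_2})$. The quadratic estimate for $\Nc$ in these norms also has constant $O(\tau^{-C_2})$. The exponent $C_2$ does not depend on $\alpha$. So for large $\alpha$ the contraction principle solves
\[
f=-\chi_1\bigl(H(Y)+\Nc(Gf)\bigr).
\]
Then $X'=Y+Gf$ is minimal where $\chi_1=1$, and $Gf$ is smaller in $\mathscr C^2$ than any prescribed power of $\tau$.

\subsection{Conclusion of the proof of Theorem \ref{th:drill}}
Restrict $X'$ to the domain formed by the part of $W$ in $M_\tau$, the neck over $|s|\le\ell$, and the parts of the cylinders over $\{|\Re\zeta|\le\ell,\ |\Im\zeta|\le\eta\}$. In $E_i$ use the ball of radius $R_1$ about the projection of $c(0)$. Near the endpoints of the arc, interpolate between the boundaries of these pieces.

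Each cylinder, with a tube about the arc removed, is a collar on the corresponding end of the neck. The cross-section of the neck is an $m$-ball with $k$ holes. So the domain is diffeomorphic to $W$ with $k$ parallel tubes removed, by a map which is the identity outside $U$. This is $W'$. To prove (d), fill the $i$-th tube by a second copy of the $i$-th cylinder, pushed off along a unit normal field and joined to the first by a rounded rim.

Define $\varpi$ as follows. On the core of the neck it is $\gamma(s)$, on the cylinders it is $\gamma(\Re\zeta)$, and on $P^0$ it is the identity. Interpolate where $\rho\sim\tau$, and compose with a retraction onto $W$ near the endpoints. Since $s-\Re\zeta=O(|y|)$, the lower bound on the metric in Lemma \ref{lem:cyl} shows that the Lipschitz constant depends only on $n$ and $N$. This gives (a).

The map $D$ is small except on the cylinders. There, by \eqref{eq:RH},
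\[
D=e-2R_1e^{-2j\eta}\,\Re\bigl((\xi_i+\imath\omega)\sin2j\zeta\bigr)+O(\eta)+o(1),
\]
where $e\in E_i$ and $|e|\le2R_1$. This gives (b). On the edges $|\Im\zeta|=\eta$, the second term has length $R_1+o(1)$. Over the boundary of the ball in $E_i$ we have $|e|\ge2R$. On the faces $\Re\zeta=\pm\ell$, the number $\sin2j\zeta$ is real by \eqref{eq:phase}, so $D$ is close to $E_i\oplus\R\xi_i=E$. This proves (c). \qed

\section{Lifting the boundary and proof of the main theorem}\label{sec:lift}

We now combine the two constructions. The following theorem is our substitute for the Riemann--Hilbert lemma.

\begin{theorem}[\bf Lifting the boundary]\label{th:lift}
Let $W$ be a compact $n$-manifold without closed components. Let $K\subset\mathring W$ be a smooth compact domain such that every component of $W\setminus K$ meets $\partial W$. Let $X\colon W\to\R^N$ be an immersion which is minimal near $K$, let $\mu\colon\overline{W\setminus K}\to S^{N-1}$ be continuous, and let $R,\eps>0$.

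Then there are a compact domain $W'\subset W$ containing $K$, a minimal immersion $X'\colon W'\to\R^N$, and a map $\varpi\colon W'\to W$ with the following properties, where $D=X'-X\circ\varpi$.
\begin{itemize}
\item[(a)] $\varpi$ is $C(n,N)$-Lipschitz for the induced metrics, equals the identity on $K$, and maps $W'\setminus K$ into $W\setminus K$.
\item[(b)] $|\ip D{\mu\circ\varpi}|<\eps$ on $W'\setminus K$.
\item[(c)] At each $x\in\partial W'$, either $|D(x)|>R$ or $\dist(\varpi(x),\partial W)<\eps$.
\item[(d)] Every component of $W\setminus W'$ meets $\partial W$. The domain $W'$ contains the image $W_0$ of $W$ under an isotopy of embeddings fixed near $K$. The map $X'$ is as close to $X$ as desired in $\mathscr C^1(W_0)$ and in $\mathscr C^\infty(K)$.
\item[(e)] The linear homotopy from $dX$ to $dX'$ over $W_0$ extends to a homotopy from $dX$ to $dX'$ through bundle monomorphisms $TW'\to\R^N$.
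\end{itemize}
\end{theorem}

\begin{proof}
Choose a smooth function $\varphi$ on $\overline{W\setminus K}$ which vanishes on $\partial K$, is positive elsewhere, and has no critical points. To obtain it, take a Morse function and push its critical points out through $\partial W$ along disjoint arcs. Let $U=\{\varphi>t\}$, with $t>0$ so small that $U$ contains $\partial W$ and the support of $H(X)$. Fix $\eps'>0$, small in terms of $\eps_0$ and $\eps/R$.

{\em Attaching the ends.} Choose $p_i$ and $\nu_i$ as in Section \ref{sec:ends}. Let $\mu^T$ be the tangential part of $\mu$. If $|\mu^T(p_i)|<\eps'$, let $Z_i$ be a catenoid. Otherwise use Example \ref{ex:three}, with accuracy $\eps'$, $e_1=\pm\mu^T/|\mu^T|$ and $e_{n+1}=\nu_i$. Take $\vartheta$ from a finite $\eps'$-net. Choose it, and the sign, so that $\sin\vartheta\,e_1+\cos\vartheta\,e_{n+1}$ is nearly parallel to the projection of $\mu(p_i)$ to $\operatorname{span}(e_1,e_{n+1})$. In both cases the free ends of $Z_i$ are orthogonal to $\mu(p_i)$ up to $O(\eps')$.

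Apply Proposition \ref{prop:ends} with an accuracy much smaller than $\eps'$. Truncate the free ends at distance $2R$ from $X(p_i)$, and move $\partial W$ slightly inward. We get a minimal immersion $X_1$ of a compact manifold $W_1$. We identify $W_1$ with $W$ minus one or two holes inside each $B_i$. Let $\varpi_1\colon W_1\to W$ collapse $B_i\cap W_1$ to $p_i$, and be the identity at distance at least $d$ from the $p_i$. Its Lipschitz constant can be taken to be at most $2$.

{\em Choosing the arcs.} Call a unit vector $v\in T_{p_i}W$ {\em allowed} if $|\mu^T(p_i)|<\eps'/2$, or if $v$ is within angle $\eps'$ of $\pm\mu^T(p_i)$. Every unit covector is at least $c(\eps')>0$ on some allowed vector. Let $\Lambda$ be large and independent of $d$.

If $\dist(p_i,\partial W)>2\Lambda d$, choose an allowed $v$ with $d\varphi(v)\ge c|d\varphi|$. Within $4d$ of $\exp_{p_i}(\Lambda d\,v)$ there is a point $p_{i'}$, and $\varphi(p_{i'})>\varphi(p_i)$. Join $p_i$ to $p_{i'}$ by a segment. If $\dist(p_i,\partial W)\le2\Lambda d$, join $p_i$ to $\partial W$ by a segment of length $O(d)$, in an allowed direction transverse to $\partial W$. Bend the segments by angles $O(\eps')$ so that they miss the other balls $B_l$.

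At an endpoint which carries a three-ended model, the direction of the segment is within $O(\eps')$ of $\pm e_1$. We can therefore continue each segment through the models at its endpoints, along a meridian or one of the curves of Example \ref{ex:three}, until it reaches the boundary of a free end. In each three-ended model we also take the curve which joins the two free ends. Since $n\ge3$, a small perturbation makes all these arcs embedded and disjoint. Each is $O(\eps')$-admissible for a plane $E\perp\mu(p_i)$, and its image has diameter $O(R)$. Since $\varphi$ increases along the chains $p_i,p_{i'},\dots$, the holes and the arcs form a forest, each tree of which has exactly one root on $\partial W$.

{\em Drilling.} Apply Theorem \ref{th:drill} to these arcs one after another, with disjoint thin neighborhoods and with $10R$ in place of $R$. If the approximations are close enough, the remaining arcs stay admissible. Let $X'\colon W'\to\R^N$ be the result, and let $\varpi$ be the composition of all the collapsing maps. As the neighborhoods are disjoint, the Lipschitz constants do not accumulate. This gives (a).

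Up to a small error, $D$ is the sum of the displacement $X_1-X\circ\varpi_1$ and a displacement from Theorem \ref{th:drill}. Both have length $O(R)$ and are nearly orthogonal to $\mu(p_i)$. Moreover, $\mu\circ\varpi-\mu(p_i)\to0$ as $d\to0$. This gives (b).

Consider a boundary point. If the second displacement is longer than $10R$, then $|D|>R$. Otherwise the point lies over a point near $\partial W$ or near the boundary of a free end. In the latter case, the first displacement has length about $2R$. The second one is small, unless we are at the endpoint of an arc. There the first is nearly orthogonal to $E$, and the second nearly lies in $E$. So $|D|>R$ again, which proves (c).

Let $W_0$ be the complement of a regular neighborhood of $\partial W$, the balls $B_i$ and the segments, which contains the drilled regions. Since these form a forest rooted on $\partial W$, the domain $W_0$ is isotopic to $W$ relative to a neighborhood of $K$. This gives (d); on $K$ we use elliptic estimates for normal graphs.

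By Theorem \ref{th:drill}(d), we can fill all but one of the tubes along each arc. Then $X'$ extends to an immersion of a domain $W''\supset W'$ which is again the complement of a rooted forest. The inclusions of $W_0$ and $W''$ into $W$ are homotopy equivalences. So $W''$ deformation retracts onto $W_0$, and (e) follows.
\end{proof}

Let $M$ and $\Omega$ be as in Theorem \ref{th:main}. Choose a smooth convex exhaustion function $\psi\colon\Omega\to[0,\infty)$ whose only critical point is its zero. Put $\psi=+\infty$ outside $\Omega$. A {\em Runge domain} is a smoothly bounded Runge compact set. Every Runge compact set has a basis of neighborhoods of this kind.

\begin{lemma}\label{lem:step}
For every $t_*>0$ there is $c(t_*)>0$ with the following property. Let $0\le t_0<t_1<t_2<t_3\le t_*$. Let $K\subset M$ be a Runge domain, and let $X\colon K\to\Omega$ be a minimal immersion with $\psi\circ X<t_1$ on $K$ and $\psi\circ X>t_0$ on $\partial K$. Let $\Xi\colon TM\to\R^N$ be a monomorphism extending $dX$.

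Then there are a Runge domain $K'\supset K$, containing any given compact set, and a minimal immersion $X'\colon K'\to\Omega$, as close to $X$ on $K$ as desired, such that:
\begin{itemize}
\item[(i)] $\psi\circ X'<t_3$ on $K'$, $\psi\circ X'>t_2$ on $\partial K'$, and $\psi\circ X'>t_0$ on $K'\setminus K$;
\item[(ii)] $\dist_{X'}(K,\partial K')\ge c(t_*)\sqrt{t_2-t_1}$;
\item[(iii)] $dX'$ extends to a monomorphism over $M$ which is homotopic to $\Xi$, by a homotopy as small as desired over $K$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose a Runge domain $W$ whose interior contains $K$ and the given compact set. The shell $\{t_0<\psi<t_3\}$ is homotopy equivalent to $S^{N-1}$, and $n\le N-1$. So $X$ extends continuously to $W$ with $\overline{W\setminus K}$ mapped into the shell and with $\psi>t_2$ on $\partial W$. By the relative $\mathscr C^0$-dense form of Hirsch's theorem \cite{Hi,Gr}, we may take the extension $X$ to be an immersion with $dX$ homotopic to $\Xi$ relative to $K$. We have $\psi\circ X<t_1$ on a collar of $\partial K$. By $\mathscr C^0$-small Nash--Kuiper corrugations in this collar \cite{Gr}, we arrange that $\psi\circ X<t_1$ at all points within distance $1$ of $K$.

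Apply Theorem \ref{th:lift} with $\mu=(\nabla\psi/|\nabla\psi|)\circ X$, with $R>\diam\{\psi\le t_3\}$, and with a small $\eps$. By convexity and (b),
\[
\psi\circ X'\ge\psi\circ X\circ\varpi-C\eps\quad\text{on }W'\setminus K.
\]
Hence $\psi\circ X'>t_0$ there, and (c) gives $\psi\circ X'>t_2$ on $\partial W'$. Fix $t$ with $\max_W\psi\circ X<t<t_3$, and put $K''=\{x\in W':\psi(X'(x))\le t\}$. This set contains $W_0$, and $\psi\circ X'>t_2$ on its boundary in $M$.

The set $K''$ is Runge. Indeed, by (d) no component of $M\setminus W'$ is relatively compact. A relatively compact component of $M\setminus K''$ would therefore lie in $W'$. Its boundary would be mapped into the convex set $\{\psi\le t\}$, which contradicts the maximum principle. Let $K'$ be a small Runge domain around $K''$. Then (i) holds.

Suppose that a path in $K''$ of small length $\lambda$ joins $K$ to a boundary point $x$ of $K''$. By (a), $\varpi(x)$ is within $C\lambda$ of the initial point. So $\psi(X(\varpi(x)))<t_1$ and $|D(x)|\le C\lambda+\eps$. By (b) and Taylor's formula,
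\[
t_2<\psi(X'(x))\le t_1+C(t_*)(\lambda^2+\eps).
\]
The required smallness of $\lambda$ depends only on $t_*$, so this proves (ii). Property (iii) follows from (e) and the homotopy extension property.

Finally, by (d) there is a diffeomorphism of $M$ which is isotopic to the identity relative to $K$ and maps $W$ onto $W_0$. Pulling back by it, we obtain $K'\supset W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Choose a Runge domain $K_0\supset K$ near which $f$ is minimal and takes values in $\Omega$. After a small translation of $f$, the set $f(\partial K_0)$ misses the zero of $\psi$. Put $X_0=f|_{K_0}$ and $\Xi_0=df$.

Choose $0=t_0<t_1<t_2<\cdots$ tending to infinity, with $\psi\circ f<t_1$ on $K_0$ and
\[
\sum_i c(\lceil t_{2i+3}\rceil)\sqrt{t_{2i+2}-t_{2i+1}}=\infty.
\]
This is achieved by dividing each unit interval into sufficiently many equal parts. Apply Lemma \ref{lem:step} successively to the quadruples $t_{2i},\dots,t_{2i+3}$. We obtain an exhaustion of $M$ by Runge domains $K_i$, minimal immersions $X_i\colon K_i\to\Omega$, and monomorphisms $\Xi_i$ extending $dX_i$.

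If the approximations are close enough, the $X_i$ converge smoothly on compact sets to a minimal immersion $X\colon M\to\Omega$ which is as close to $f$ on $K$ as desired. We can also ensure that
\[
\psi\circ X>t_{2i}-1\ \text{ on }K_{i+1}\setminus K_i,\qquad
\dist_X(K_i,\partial K_{i+1})\ge\tfrac12\dist_{X_{i+1}}(K_i,\partial K_{i+1}).
\]
The first inequality shows that $X$ is proper, and the second that it is complete. The homotopies from $\Xi_i$ to $\Xi_{i+1}$ can be taken summably small on each compact set. Their concatenation is a homotopy of monomorphisms from $df$ to $dX$. By Hirsch's theorem, $X$ is regularly homotopic to $f$.
\end{proof}

Corollary \ref{cor:top} is the case $K=\varnothing$. Corollary \ref{cor:runge} follows by taking $M=\mathring W$ and letting $K$ be the complement of a thin open collar of $\partial W$.

\begin{thebibliography}{99}

\bibitem{ADFL} A. Alarc\'on, B. Drinovec Drnov\v sek, F. Forstneri\v c and F. J. L\'opez, Minimal surfaces in minimally convex domains, Trans. Amer. Math. Soc. 371 (2019), 1735--1770.

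\bibitem{AF} A. Alarc\'on and F. Forstneri\v c, The Calabi--Yau problem, null curves, and Bryant surfaces, Math. Ann. 363 (2015), 913--951.

\bibitem{AFL} A. Alarc\'on, F. Forstneri\v c and F. J. L\'opez, {\em Minimal surfaces from a complex analytic viewpoint}, Springer, 2021.

\bibitem{AL} A. Alarc\'on and F. J. L\'opez, Minimal surfaces in $\R^3$ properly projecting into $\R^2$, J. Differential Geom. 90 (2012), 351--381.

\bibitem{AM} S. Aryan and A. D. McWeeney, On the Calabi--Yau conjectures for minimal hypersurfaces in higher dimensions, arXiv:2602.16048.

\bibitem{Ba} R. Bartnik, The mass of an asymptotically flat manifold, Comm. Pure Appl. Math. 39 (1986), 661--693.

\bibitem{DF} B. Drinovec Drnov\v sek and F. Forstneri\v c, Minimal hulls of compact sets in $\R^3$, Trans. Amer. Math. Soc. 368 (2016), 7477--7506.

\bibitem{FP} S. Fakhi and F. Pacard, Existence result for minimal hypersurfaces with a non-zero finite number of planar ends, Manuscripta Math. 103 (2000), 465--512.

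\bibitem{FMM} L. Ferrer, F. Mart\'\i n and W. H. Meeks III, Existence of proper minimal surfaces of arbitrary topological type, Adv. Math. 231 (2012), 378--413.

\bibitem{Gr} M. Gromov, {\em Partial differential relations}, Springer, 1986.

\bibitem{Hi} M. W. Hirsch, Immersions of manifolds, Trans. Amer. Math. Soc. 93 (1959), 242--276.

\bibitem{Ho} L. H\"ormander, {\em Linear partial differential operators}, Springer, 1963.

\bibitem{JM} L. P. Jorge and W. H. Meeks III, The topology of complete minimal surfaces of finite total Gaussian curvature, Topology 22 (1983), 203--221.

\bibitem{KP} S. Kaabachi and F. Pacard, Riemann minimal surfaces in higher dimensions, J. Inst. Math. Jussieu 6 (2007), 613--637.

\bibitem{Ka} N. Kapouleas, Doubling and desingularization constructions for minimal surfaces, arXiv:1012.5788.

\bibitem{LL} J. Le Rousseau and G. Lebeau, On Carleman estimates for elliptic and parabolic operators. Applications to unique continuation and control of parabolic equations, ESAIM Control Optim. Calc. Var. 18 (2012), 712--747.

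\bibitem{MMP} F. Mahmoudi, R. Mazzeo and F. Pacard, Constant mean curvature hypersurfaces condensing on a submanifold, Geom. Funct. Anal. 16 (2006), 924--958.

\bibitem{MaMo} A. Malchiodi and M. Montenegro, Boundary concentration phenomena for a singularly perturbed elliptic problem, Comm. Pure Appl. Math. 55 (2002), 1507--1568.

\bibitem{MM} F. Mart\'\i n and S. Morales, Complete proper minimal surfaces in convex bodies of $\R^3$, Duke Math. J. 128 (2005), 559--593.

\bibitem{Mo} N. M. M\o ller, Calabi's conjectures for hypersurfaces, arXiv:2612.41446.

\bibitem{Na} N. Nadirashvili, Hadamard's and Calabi--Yau's conjectures on negatively curved and minimal surfaces, Invent. Math. 126 (1996), 457--465.

\bibitem{PR} J. P\'erez and A. Ros, The space of properly embedded minimal surfaces with finite total curvature, Indiana Univ. Math. J. 45 (1996), 177--204.

\bibitem{RS} A. R\"uland and M. Salo, Quantitative Runge approximation and inverse problems, Int. Math. Res. Not. (2019), no. 20, 6216--6234.

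\end{thebibliography}

\end{document}
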